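\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Clock spacing and absolutely continuous spectrum]{Clock spacing
characterizes the absolutely continuous spectrum of ergodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a one-dimensional ergodic Schr\"odinger operator or Jacobi matrix has purely absolutely continuous spectrum on a set if and only if its unfolded finite-volume eigenvalues have clock statistics at almost every energy of that set, with respect to the density of states. This is the converse of the Avila--Last--Simon theorem. Nothing is assumed about the density of states, so singular continuous spectra of zero Lebesgue measure are covered. There is moreover a universal gap: on the singular spectrum, the level statistics deviate from clock by at least an absolute constant at arbitrarily large volumes. We also obtain the corresponding converse for the asymptotics of Christoffel functions.
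\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that, for ergodic operators in one dimension, absolute continuity of the spectrum can be read off from the spacing of eigenvalues. By an \emph{ergodic family} we mean either
\[
H_\omega=-\frac{d^2}{dx^2}+V_\omega\quad\text{on }L^2(\R),
\]
where $V_\omega$ is a bounded, real, measurable, stationary ergodic process, or
\[
(H_\omega u)(k)=a_{k-1}u(k-1)+b_ku(k)+a_ku(k+1)\quad\text{on }\ell^2(\Z),
\]
where $(a_k,b_k)$ is a real stationary ergodic sequence with $a_k>0$ and $a_k,a_k^{-1},b_k$ bounded.

The eigenvalues of the \emph{box} $[s,t]$ are those of the restriction of $H_\omega$ to $(s,t)$ with Neumann boundary conditions. For Jacobi matrices we round $s$ and $t$ down to integers and restrict to the sites $s<k<t$. All our boxes will have lengths tending to infinity, so the rounding plays no role. If $n_{s,t}(E)$ is the number of eigenvalues below $E$, then almost surely
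\[
N(E)=\lim_{L\to\infty}\frac{n_{0,L}(E)}{L},\qquad E\in\R,
\]
where $N$ is continuous and deterministic. The measure $\rho=dN$ is the density of states. With $\gamma$ the Lyapunov exponent, put
\[
\Sigma=\{\xi\in\R:\ \gamma(\xi)=0,\ N'(\xi)\text{ exists and }0<N'(\xi)<\infty\}.
\]
By Kotani theory, the restrictions of $\rho$ to $\Sigma$ and to $\R\setminus\Sigma$ are the averages of the absolutely continuous and of the singular parts of the spectral measures; see Appendix~\ref{app:K}. Hence, for a Borel set $B$,
\begin{equation}\label{eq:pure}
H_\omega\text{ is almost surely purely absolutely continuous on }B
\iff \rho(B\setminus\Sigma)=0 .
\end{equation}

Label the eigenvalues of $[0,L]$ so that $\dots<\xi^L_{-1}<\xi\le\xi^L_0<\xi^L_1<\cdots$. Level statistics are studied after \emph{unfolding}, that is, in the variable $LN(E)$, in which the mean spacing is one. The unfolded spacings are
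\[
\Delta_j^L(\xi)=L\bigl(N(\xi^L_{j+1})-N(\xi^L_j)\bigr),
\]
with $\Delta_j^L=\infty$ if one of the two eigenvalues does not exist. The family has \emph{clock statistics} at $\xi$ if $\Delta^L_j(\xi)\to1$ in probability as $L\to\infty$, for each $j\in\Z$. This holds, for instance, if the unfolded eigenvalue process converges in law to a randomly shifted copy of $\Z$. Our main result is that on the singular spectrum even an approximate form of this property fails.

\begin{theorem}\label{thm1}
There is an absolute constant $\delta>0$ such that for every ergodic family and $\rho$-almost every $\xi\in\R\setminus\Sigma$,
\[
\limsup_{L\to\infty}\ \PP\Bigl(\max_{|j|\le1/\delta}|\Delta^L_j(\xi)-1|>\delta\Bigr)\ge\delta .
\]
\end{theorem}

That absolutely continuous spectrum produces clock spacing is well established. For regular measures this goes back to the Christoffel function asymptotics of M\'at\'e, Nevai and Totik \cite{MNT} and their combination with universality \cite{SimonTwo,Totik}; see also \cite{LS}. Eichinger \cite{Ei} proved the corresponding results for regular continuum Schr\"odinger operators, on intervals where the spectral density is positive and continuous. For ergodic Jacobi matrices, Avila, Last and Simon \cite{ALS} proved clock spacing almost everywhere on $\Sigma$. Eichinger, Luki\'c and Simanek \cite{ELS} then found a local criterion in terms of the Weyl function, which was developed further in \cite{ELW,ELY}.

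The converse is false for general operators. Breuer \cite{Br} constructed purely singular measures whose orthogonal polynomials have the same clock spacing as those of the free Jacobi matrix, and \cite{BW} contains continuum examples. For ergodic operators with singular spectrum, Poisson statistics are known in the localized regime of random models \cite{Mo,Mi,GK}. For certain fractal measures, new scaling limits were recently found in \cite{EKLY}. We know of no earlier result which deduces pure absolute continuity from level statistics for general ergodic families. Theorem~\ref{thm1} gives one.

\begin{theorem}\label{thm2}
For every ergodic family and $\rho$-almost every $\xi$ the following are equivalent:
\begin{enumerate}[(i)]
\item $\xi\in\Sigma$;
\item almost surely, $\Delta_j^L(\xi)\to1$ for all $j\in\Z$;
\item the family has clock statistics at $\xi$.
\end{enumerate}
In particular, $H_\omega$ is almost surely purely absolutely continuous on a Borel set $B$ if and only if it has clock statistics at $\rho$-almost every point of $B$.
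\end{theorem}

The new implication is (iii)$\Rightarrow$(i). It is essential that the exceptional set is null for $\rho$, and not only for Lebesgue measure. At Lebesgue almost every energy, Kotani theory leaves just two options: absolutely continuous spectrum or $\gamma>0$. But the whole spectrum may be a Lebesgue null set on which $\gamma$ vanishes, as for the Fibonacci Hamiltonian and the critical almost Mathieu operator \cite{Su,AK}. The unfolding is then a singular change of variables, which could a priori turn irregular spacings into equal ones. Theorem~\ref{thm1} says that it cannot do so at all large volumes. The constant $\delta$ comes from a compactness argument and is not explicit.

There is a similar, much simpler, dichotomy for Christoffel functions. Let $v$ be the solution of $H_\omega v=\xi v$ with $v(0)=1$, $v'(0)=0$, and let $\lambda_L(\xi)=(\int_0^Lv^2)^{-1}$. For Jacobi matrices take $v(0)=0$, $v(1)=1$ and sum over $0<k\le L$. Let $f_\omega$ be the density of the corresponding half-line spectral measure.

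\begin{theorem}\label{thm3}
For $\rho$-almost every $\xi$, almost surely,
\[
\lim_{L\to\infty}L\lambda_L(\xi)=\frac{f_\omega(\xi)}{N'(\xi)}\in(0,\infty)\quad\text{if }\xi\in\Sigma,
\qquad
\liminf_{L\to\infty}L\lambda_L(\xi)=0\quad\text{if }\xi\notin\Sigma .
\]
\end{theorem}

For Jacobi matrices the first half is again due to \cite{ALS}.

The proof of Theorem~\ref{thm1} rests on two observations. First, moving an endpoint of a long box slightly acts like a change of boundary condition. If all boundary conditions arise in this way, clock spacing says that the analytic map sending an eigenvalue to the next one preserves $\rho$. There is one such map for each length, and together they force $\rho$ to be nearly flat at the scale of the level spacing. Second, at a flat scale the density of $\rho$ is given by a superadditive Gram determinant. So it cannot drop appreciably when the scale is refined, and a density which cannot drop has no room to concentrate. The rescaling of canonical systems that we use comes from \cite{ELS}, and the Gram determinant appears in \cite{KKL}. Passing flatness from one scale to the next is in the spirit of Preiss \cite{Pr}.

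Section~\ref{sec:gram} contains two deterministic lemmas on eigenvalue counting. Section~\ref{sec:good} studies boxes whose eigenvalues are nearly equally spaced. We find one flat scale in Section~\ref{sec:flat}, and show in Section~\ref{sec:persist} that flatness persists at finer scales. The theorems are proved in Section~\ref{sec:proofs}. Two appendices state what we need about canonical systems and from Kotani theory.

\section{Gram matrices and eigenvalue counting}\label{sec:gram}

Fix $\omega$ and $\xi\in\R$, and consider the plane of real solutions of $H_\omega u=\xi u$. It carries the Wronskian
\[
W(u,v)=u'v-uv',\qquad\text{respectively}\qquad W(u,v)=a_k\bigl(u(k)v(k+1)-u(k+1)v(k)\bigr).
\]
A \emph{frame} is a basis $u_1,u_2$ with $W(u_1,u_2)=1$. It identifies the plane with $\R^2$. Let $e_x$ be the solution with $e_x(x)=1$, $e_x'(x)=0$, respectively with $e_x(x)=0$, $a_xe_x(x+1)=1$. As a function of the energy, $W_{s,t}=W(e_s,e_t)$ is entire. Its zeros are simple and are the eigenvalues of $[s,t]$. Its sign near $-\infty$ is the same for all boxes.

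Given a frame, define
\[
Q_{s,t}=\Bigl(\int_s^tu_iu_j\,dx\Bigr)_{i,j=1,2},\qquad D_{s,t}=\sqrt{\det Q_{s,t}},
\]
with a sum over $s<k\le t$ in the discrete case. The number $D_{s,t}$ does not depend on the frame. By Minkowski's determinant inequality,
\begin{equation}\label{eq:super}
D_{s,t}\ge D_{s,x}+D_{x,t},\qquad s<x<t .
\end{equation}
A frame is \emph{adapted} to $[s,t]$ if $Q_{s,t}=D_{s,t}\Id$. Such a frame is unique up to rotation.

Fix a scale $r>0$. If $\psi$ is a solution at energy $\xi+rz$, let $y(x,z)$ be the coordinate vector of the solution at energy $\xi$ that has the same Cauchy data as $\psi$ at $x$. In the discrete case the Cauchy data are the values at $x$ and $x+1$. Variation of constants gives the canonical system
\begin{equation}\label{eq:can}
dy=z\begin{pmatrix}0&-1\\1&0\end{pmatrix}r\,dQ_{s,x}\,y .
\end{equation}
For real $z$, let $\theta(z)$ be a continuous argument of $y(t,z)$, where $y(s,z)=e_s$. We call $\theta$ the \emph{Pr\"ufer angle} of $[s,t]$ at scale $r$. It is increasing, and
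\begin{equation}\label{eq:eig}
\xi+rz\text{ is an eigenvalue of }[s,t]\iff\theta(z)\equiv\arg e_t\pmod\pi .
\end{equation}
Equation \eqref{eq:can} also shows that
\begin{equation}\label{eq:count}
|\theta(z)-\theta(0)|\le|z|\,r\tr Q_{s,t}.
\end{equation}
The convergence properties (A1) and (A2) of these systems are stated in Appendix~\ref{app:C}.

Let $s<x<t$, and take a frame whose first vector is parallel to $e_x$. Let $y^+$ and $y^-$ be the values at $x$ of the solutions of \eqref{eq:can} with $y(t)=e_t$ and $y(s)=e_s$, respectively. Then $m_\pm=\pm y_1^\pm/y_2^\pm$ are the Weyl functions of $[x,t]$ and $[s,x]$ at the point $x$. They are meromorphic Herglotz functions with poles at the rescaled eigenvalues of these boxes. Changing the frame replaces $m_+$ by $cm_++c'$, and all $c>0$, $c'\in\R$ occur.

\begin{lemma}\label{lem:krein}
Let $M=m_++m_-$. If $E=\xi+rz\in\R$ is not an eigenvalue of $[s,x]$, $[x,t]$ or $[s,t]$, then
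\begin{equation}\label{eq:krein}
\frac1\pi\arg M(z+i0)=n_{s,x}(E)+n_{x,t}(E)-n_{s,t}(E)+c_0\in\{0,1\},
\end{equation}
where $c_0=0$ in the continuum case and $c_0=1$ in the discrete case.
\end{lemma}

\begin{proof}
The Herglotz function $M$ is a constant multiple of $W_{s,t}/(W_{s,x}W_{x,t})$. Its argument equals $c_0\pi$ near $-\infty$. It increases by $\pi$ at each pole and decreases by $\pi$ at each zero.
\end{proof}

The next lemma turns information on eigenvalues into a bound on solutions. It will provide compactness when nothing is known about $\rho$.

\begin{lemma}\label{lem:link}
Let $s_1,s_2\le x_1<x_2<x_3\le t_1,t_2$. Suppose that $\xi$ is at distance at least $d>0$ from the eigenvalues of the four boxes $[s_i,t_j]$, and that $\sum_{i,j}n_{s_i,t_j}(\xi)$ is odd. Then
\[
D_{x_1,x_2}D_{x_2,x_3}\le d^{-2}.
\]
\end{lemma}

\begin{proof}
Write $\|\cdot\|_-$ and $\|\cdot\|_+$ for the $L^2$ norms on $(x_1,x_2]$ and $(x_2,x_3]$. The resolvent of the box $[s_i,t_j]$ has norm at most $1/d$. Its kernel is $\pm e_{s_i}(x)e_{t_j}(x')/W_{s_i,t_j}$ for $x<x'$. Therefore
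\[
\|e_{s_i}\|_-\|e_{t_j}\|_+\le|W_{s_i,t_j}|/d .
\]
By the parity assumption, the two products on the right of the Pl\"ucker identity
\[
W_{s_1,s_2}W_{t_1,t_2}=W_{s_1,t_1}W_{s_2,t_2}-W_{s_1,t_2}W_{s_2,t_1}
\]
have opposite signs. So $|W_{s_1,s_2}W_{t_1,t_2}|\ge|W_{s_1,t_1}W_{s_2,t_2}|>0$. Hadamard's inequality for Gram determinants now gives
\[
D_{x_1,x_2}D_{x_2,x_3}\le\frac{\|e_{s_1}\|_-\|e_{s_2}\|_-}{|W_{s_1,s_2}|}\cdot
\frac{\|e_{t_1}\|_+\|e_{t_2}\|_+}{|W_{t_1,t_2}|}\le d^{-2}.\qedhere
\]
\end{proof}

\section{Boxes with equally spaced eigenvalues}\label{sec:good}

Theorem~\ref{thm1} will be proved by contradiction. Throughout Sections~\ref{sec:good}--\ref{sec:persist} we are given a sequence of ergodic families, numbers $\delta_n\to0$ and $L_n^0\ge1$, and compact sets $S_n$ with $\rho(S_n)>0$, such that
\begin{equation}\label{eq:H}
\PP\Bigl(\max_{|j|\le1/\delta_n}|\Delta_j^L(\xi)-1|>\delta_n\Bigr)\le\delta_n
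\qquad\text{for all }\xi\in S_n,\ L\ge L_n^0 .
\end{equation}
The objects $\PP,N,\rho,Q,\dots$ refer to the $n$th family, and limits are taken as $n\to\infty$. A sequence of lengths $L_n$ is \emph{large} if $L_n/L_n^0\to\infty$.

\begin{definition}
Let $\xi_j$ be the eigenvalues of $[s,t]$, labeled from $\xi$. The box is \emph{good} at $\xi$ if
\[
\bigl|(t-s)\bigl(N(\xi_{j+1})-N(\xi_j)\bigr)-1\bigr|\le\delta_n\qquad\text{for }|j|\le1/\delta_n .
\]
Its \emph{phase} is $\phi_{s,t}(\xi)=(t-s)(N(\xi)-N(\xi_{-1}))\in\R/\Z$. If $\xi_{-1}$ does not exist, the phase is $0$.
\end{definition}

By stationarity, \eqref{eq:H} applies to every box of length at least $L_n^0$. Given $\xi_n$ and $L_n$, we call $u=L_n(N(E)-N(\xi_n))$ the \emph{unfolded coordinate} of $E$. Suppose that boxes of length $(a+o(1))L_n$, $a>0$, are good at $\xi_n$ and that their phases tend to $\alpha$. Then the unfolded coordinates of their eigenvalues converge, with multiplicity one, to the progression $\{u:au+\alpha\in\Z\}$. Below, $\{x\}$ is the fractional part of a real number $x$.

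\begin{lemma}\label{lem:add}
Suppose that two adjacent boxes and their union are good at $\xi_n$. Let the two lengths be $(a+o(1))L_n$ and $(b+o(1))L_n$, with $a,b>0$ and $a/b$ irrational, and let the two phases tend to $\alpha$ and $\beta$. Then the phase of the union tends to $\alpha+\beta$. Outside the three limiting progressions, the function \eqref{eq:krein} tends, in the unfolded coordinate, to
\begin{equation}\label{eq:add}
1-\bigl\lfloor\{au+\alpha\}+\{bu+\beta\}\bigr\rfloor .
\end{equation}
\end{lemma}

\begin{proof}
Along a subsequence, the third phase tends to $\alpha+\beta+\e$ with $0\le\e<1$, and \eqref{eq:krein} tends to $c-\lfloor\{au+\alpha\}+\{bu+\beta\}+\e\rfloor$ for an integer $c$. If $\e>0$, Kronecker's theorem shows that this function takes three different values on open sets. That contradicts Lemma~\ref{lem:krein}. Hence $\e=0$, and then $c=1$.
\end{proof}

Next we show that, where $\rho$ is flat, the system \eqref{eq:can} is asymptotically free.

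\begin{lemma}\label{lem:free}
Let $\xi_n\in S_n$, let $L_n$ be large, and suppose that
\[
L_n\bigl(N(\xi_n+r_nx)-N(\xi_n)\bigr)\to x\qquad\text{for all }x\in\R .
\]
Then, in a frame at $\xi_n$ adapted to $[0,L_n]$, we have $r_nQ_{0,tL_n}\to\pi t\,\Id$ in probability, locally uniformly in $t\ge0$.
\end{lemma}

\begin{proof}
Consider the boxes $[-\sqrt2aL_n,0]$, $[0,aL_n]$ and $[-\sqrt2aL_n,aL_n]$ for rational $a>0$. There are events $\Omega_n$, with $\PP(\Omega_n)\to1$, on which each of these boxes is good once $n$ is large enough. It suffices to prove convergence for an arbitrary choice of $\omega_n\in\Omega_n$, along a subsequence of any given subsequence. We may thus assume that all the phases converge.

Fix $a$, put $b=\sqrt2a$, and consider the Weyl functions $m_\pm$ at the point $0$ and at scale $r_n$. The function \eqref{eq:add} is $1/\pi$ times the boundary argument of
\[
M_\infty(z)=-\cot\pi(az+\alpha)-\cot\pi(bz+\beta).
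\]
We use Lemma~\ref{lem:add} and dominated convergence in the exponential representation
\[
\log M(z)=\log|M(i)|+\frac1\pi\int_\R\Bigl(\frac1{x-z}-\frac x{1+x^2}\Bigr)\arg M(x+i0)\,dx .
\]
This gives $c_n(m_++m_-)\to M_\infty$ for suitable $c_n>0$.

Let $g$ be a limit point of $c_n(m_+-\Re m_+(i))$. Both $g$ and $M_\infty-g$ have nonnegative imaginary part. Their representing measures are carried by $\{ax+\alpha\in\Z\}$ and $\{bx+\beta\in\Z\}$, respectively, and these sets share at most one point. Consequently $g$ has no linear term, and its measure has mass $1/(\pi a)$ at each point of the first progression. There is at most one exception, where the mass is at most $2/(\pi a)$. As $a\to\infty$, such functions $g$ converge to the constant $i$.

By a diagonal argument there are $a_n\to\infty$ and frames in which the Weyl functions of $[0,a_nL_n]$ tend to $i$. By (A2), for every $t'\ge0$ there are points $x_n$ with $r_n\tr Q_{0,x_n}\to2\pi t'$. For any such points $r_nQ_{0,x_n}\to\pi t'\Id$, and the Pr\"ufer angles of $[0,x_n]$ satisfy $\theta(z)-\theta(0)\to\pi t'z$.

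Now let $t>0$ be rational. The box $[0,tL_n]$ is good, so by \eqref{eq:eig} its Pr\"ufer angle satisfies
\[
\limsup_{n\to\infty}|\theta(z)-\theta(0)-\pi tz|\le2\pi,\qquad z>0 .
\]
As the right endpoint of a box increases, $\theta(z)-\theta(0)$ cannot cross a multiple of $\pi$ downwards. Taking $t'>t$ and $z$ large, we see that $tL_n<x_n$ eventually, so $r_n\tr Q_{0,tL_n}$ is bounded. If $2\pi t''$ is one of its limit points, then $|t''-t|z\le2$ for all $z>0$, so $t''=t$. Hence $r_nQ_{0,tL_n}\to\pi t\,\Id$, and by monotonicity the convergence is locally uniform. The case $t=1$ shows that our frames differ from adapted ones by matrices tending to $\Id$.
\end{proof}

At most energies the phases are equidistributed as the length varies.

\begin{lemma}\label{lem:equi}
Let $L_n$ be large, and let $I_n$ be bounded intervals with $L_n\rho(I_n)\to\infty$ and $\rho(I_n\setminus S_n)=o(\rho(I_n))$. There are Borel sets $A_n\subset I_n\cap S_n$ with $\rho(A_n)/\rho(I_n)\to1$ such that for every choice of $\xi_n\in A_n$:
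\begin{enumerate}[(i)]
\item $\int_a^b\exp\bigl(2\pi ik\phi_{0,tL_n}(\xi_n)\bigr)\,dt\to0$ in probability, for all $0\le a<b$ and $k\in\Z\setminus\{0\}$;
\item $L_n\,\rho\{E\notin S_n:|N(E)-N(\xi_n)|\le20/L_n\}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinate $w=L_nN(\xi)$, the measure $L_n\rho$ becomes Lebesgue measure, and $I_n$ becomes an interval whose length tends to infinity. Fix $k$ and $0<a<b$, and let $Z(w)$ be the integral in (i). Fix also $U>0$.

If $[0,tL_n]$ is good at $w$ with phase $\phi(t)$, then its phase at $w+u$ is $\phi(t)+tu+o(1)$, uniformly for $0\le u\le U$. When $w$ corresponds to a point of $S_n$, the set of $t\in[a,b]$ for which the box is not good has expected measure $o(1)$. For such $w$, Plancherel's theorem gives
\[
\EE\,\frac1U\int_0^U|Z(w+u)|^2du
\le\EE\,\frac1U\int_\R\Bigl|\int_a^be^{2\pi ik(\phi(t)+tu)}dt\Bigr|^2du+o(1)
\le\frac{b-a}U+o(1).
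\]
Average over $w$, let $n\to\infty$, and then let $U\to\infty$. This shows that the $\rho$-average of $\EE|Z|^2$ over $I_n$ tends to zero. By Fubini's theorem, so does the average of the quantity in (ii). Markov's inequality and a diagonal argument over $k$ and rational $a,b$ produce the sets $A_n$.
\end{proof}

\section{A scale at which the density of states is flat}\label{sec:flat}

The following elementary lemma is the source of regularity for $N$.

\begin{lemma}\label{lem:reg}
Let $U$ be an open interval, let $A\subset\R$ have positive Lebesgue measure, and let $X$ be nondecreasing on an interval containing $U$ and $U+A$. Suppose that for every $a\in A$ there is a $C^1$ function $T_a$ with $T_a'>0$, defined on an interval containing $X(U)$, such that
\begin{equation}\label{eq:conj}
X(u+a)=T_a(X(u))
\end{equation}
for all but countably many $u\in U$. Then $X$ is differentiable at every point of $U$, and \eqref{eq:conj} holds on all of $U$.
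\end{lemma}

\begin{proof}
The one-sided limits of $X$ satisfy \eqref{eq:conj} at every $u\in U$. A jump at $u$ would therefore produce jumps at the uncountably many points $u+a$. So $X$ is continuous on $U$, and \eqref{eq:conj} holds there. Given $u\in U$, choose $a\in A$ such that $X$ is differentiable at $u+a$. Then $X=T_a^{-1}\circ X(\cdot+a)$ is differentiable at $u$.
\end{proof}

\begin{proposition}\label{prop:flat}
After passing to a subsequence, there are $\xi_n^*\in\R$, $r_n^*>0$ and large integers $L_n^*$ such that
\begin{equation}\label{eq:flat}
L_n^*\bigl(N(\xi_n^*+r_n^*x)-N(\xi_n^*)\bigr)\to x\qquad\text{locally uniformly in }x,
\end{equation}
and the intervals $I_n=[\xi_n^*,\xi_n^*+r_n^*)$ satisfy $\rho(I_n\setminus S_n)=o(\rho(I_n))$.
\end{proposition}

\begin{proof}
Take short intervals around $\rho$-density points of $S_n$, and then take $L_n$ so large that Lemma~\ref{lem:equi} applies to them. Let $\xi_n$ satisfy the conclusions of that lemma. For $0\le u\le10$, let $E_n(u)$ be the smallest energy with unfolded coordinate $u$. These energies exist for large $n$, because there are good boxes of length $L_n$. Put
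\[
r_n=E_n(10)-E_n(0),\qquad X_n(u)=\frac{E_n(u)-E_n(0)}{r_n}.
\]
By Helly's theorem we may assume that $X_n\to X$ pointwise on $[0,10]$. Since $X(0)=0$ and $X(10)=1$, there is $u_0\in[0,10]$ such that $X$ is nonconstant on every relative neighborhood of $u_0$.

In this proof we write $\langle s,t\rangle$ for the box $[sL_n,tL_n]$. Goodness and phases refer to $\xi_n$. By \eqref{eq:H}, Lemma~\ref{lem:equi}(i) and stationarity, we can fix $\omega_n$ with the following properties.
\begin{itemize}
\item The pairs $0\le s<t\le6$ for which $\langle s,t\rangle$ is not good have area $o(1)$.
\item For $s=0,1,3$, the box $\langle s,t\rangle$ is good for all $t\in[s,6]$ outside a set of measure $o(1)$. Moreover, the image of $dt$ under $t\mapsto(t,\phi_{sL_n,tL_n})$ tends to Lebesgue measure on $[s,6]\times\R/\Z$.
\end{itemize}
For $s=0,1,3$ we can therefore choose good boxes $\langle s,t_n\rangle$ for which $t_n$ and the phase have any prescribed limits. In doing so, $t_n$ can avoid any given sets of measure $o(1)$.

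\emph{Step 1: a bound on $D$.} Choose $s_n\to1/\sqrt2$ such that $\langle0,s_n\rangle$ is good with phase tending to $\frac12-u_0/\sqrt2$, and such that $\langle s_n,t\rangle$ is good for all $t\in[5,6]$ outside a set of measure $o(1)$. Then choose $t_n,t_n'\to6$ such that the four boxes
\begin{equation}\label{eq:four}
\langle0,t_n\rangle,\quad\langle0,t_n'\rangle,\quad\langle s_n,t_n\rangle,\quad\langle s_n,t_n'\rangle
\end{equation}
are good, and the phases of the first two tend to $\frac14-6u_0$ and $\frac34-6u_0$. We may assume that the other two phases converge as well.

Apply Lemma~\ref{lem:add} to $\langle0,t_n\rangle$ and $\langle0,t_n'\rangle$, each split at $s_n$. At $u=u_0$ the two fractional parts in \eqref{eq:add} are $\frac12,\frac34$ in the first case and $\frac12,\frac14$ in the second. So \eqref{eq:add} equals $0$ in the first case and $1$ in the second, and none of the limiting progressions contains $u_0$. Hence there is $\e>0$ with the following property for large $n$. On the energy interval where $|u-u_0|\le\e$, the boxes \eqref{eq:four} have no eigenvalues, and the sum of their counting functions is odd.

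By the choice of $u_0$, the part of this interval inside $[E_n(0),E_n(10)]$ has length at least $2cr_n$, for some $c>0$. Let $\tilde\xi_n$ be the midpoint of that part. Apply Lemma~\ref{lem:link} at $\tilde\xi_n$ with $(x_1,x_2,x_3)=(L_n,3L_n,5L_n)$. Along a subsequence, for $s=1$ or for $s=3$, we obtain
\[
r_nD_{sL_n,(s+2)L_n}\le1/c\qquad\text{at the energy }\tilde\xi_n .
\]

\emph{Step 2: differentiability of $X$.} Use a frame at $\tilde\xi_n$ adapted to $\langle s,s+2\rangle$, and apply (A1) at scale $r_n$. We regard Pr\"ufer angles as functions of $x=(E-E_n(0))/r_n$. This is a bounded shift of the variable, which we may assume to converge. For all but countably many $t\in(1,2)$ there is then a function $\theta_t$ to which the Pr\"ufer angles of $\langle s,s+t_n\rangle$ converge whenever $t_n\to t$.

Fix such a $t$ and put $a=1/t$. Let $u\in(0,9)$ be such that $X$ is continuous at $u$ and at $u+a$. Choose good boxes $\langle s,s+t_n\rangle$ with $t_n\to t$ and phase tending to $-tu$. Each has two consecutive eigenvalues whose unfolded coordinates tend to $u$ and $u+a$. Their $x$-coordinates tend to $X(u)$ and $X(u+a)$, so \eqref{eq:eig} gives
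\[
\theta_t(X(u+a))=\theta_t(X(u))+\pi .
\]
Thus neither $X|_{(0,9)}$ nor $\theta_t$ is constant. By (A1), $\theta_t'>0$. So \eqref{eq:conj} holds with $T_a=\theta_t^{-1}(\theta_t+\pi)$. By Lemma~\ref{lem:reg}, $X$ is differentiable everywhere on $(0,9)$. The mean value theorem gives $u_*\in(0,9)$ with $X'(u_*)>0$.

\emph{Step 3: magnification.} Put $\xi_n^*=E_n(u_*)$, $r_n^*=h_nX'(u_*)r_n$ and $L_n^*=\lceil L_n/h_n\rceil$. If $h_n\to0$ slowly enough, then
\[
\frac{X_n(u_*+h_nu)-X_n(u_*)}{h_nX'(u_*)}\to u\qquad\text{for all }u\in\R,
\]
and the quantity in Lemma~\ref{lem:equi}(ii) is $o(h_n)$. Inverting the first relation gives \eqref{eq:flat}. The second gives the claim about $I_n$.
\end{proof}

\section{Persistence of flatness}\label{sec:persist}

We keep the objects of Proposition~\ref{prop:flat}. The number $\kappa_n=1/(r_n^*L_n^*)$ is the approximate density of $\rho$ on $I_n$. Let $\ell_n=k_nL_n^*$, where the integers $k_n$ tend to infinity so slowly that
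\begin{equation}\label{eq:init}
\ell_n\Bigl(N\Bigl(\xi+\frac x{\kappa_n\ell_n}\Bigr)-N(\xi)\Bigr)\to x
\end{equation}
uniformly for $\xi\in I_n$ and locally uniformly in $x$. Let $A_n\subset I_n\cap S_n$ be the sets given by Lemma~\ref{lem:equi} for $I_n$ and $\ell_n$.

That lemma discards a small set of energies, and we cannot afford to discard a new one at every finer scale. Instead we record its conclusion in a form that involves only solutions at the energy $\xi$.

\begin{lemma}\label{lem:cell}
Let $\xi_n\in A_n$, and use a frame adapted to $[0,\ell_n]$. Then, in probability, $D_{0,\ell_n}/(\kappa_n\ell_n)\to\pi$, and the distribution of $\arg e_x$ modulo $\pi$, for $x$ uniform in $[0,\ell_n]$, tends to the uniform distribution.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:init} and Lemma~\ref{lem:free}. By the same lemma and (A1), the Pr\"ufer angle of $[0,t\ell_n]$ at scale $1/(\kappa_n\ell_n)$ is $\arg e_0+\pi tz+o(1)$ in probability, uniformly for $t\le1$ and bounded $z$. Apply \eqref{eq:eig} to the eigenvalue $\xi_{-1}$. For good boxes with $t$ bounded away from $0$ this yields
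\[
\arg e_{t\ell_n}\equiv\arg e_0-\pi\phi_{0,t\ell_n}(\xi_n)+o(1)\pmod\pi .
\]
The second claim now follows from Lemma~\ref{lem:equi}(i) and Weyl's criterion.
\end{proof}

By (A1) there is an absolute constant $\eta>0$ with the following property. If $\|rQ_{0,tL}-t\,\Id\|\le\eta$ for all $t\in[0,1]$, then for each such $t$ the Pr\"ufer angle of $[0,tL]$ at scale $r$ satisfies
\begin{equation}\label{eq:C2}
|\theta'(z)-t|\le\tfrac1{10},\qquad|\theta''(z)|\le1\qquad\text{for }|z|\le10 .
\end{equation}

\begin{definition}
The box $[0,L]$ is \emph{round} at $\xi$ if $\kappa_nL\le D_{0,L}\le10\kappa_nL$ and, in an adapted frame,
\[
\|Q_{0,tL}/D_{0,L}-t\,\Id\|\le\eta\qquad\text{for }0\le t\le1 .
\]
We say that $R(\xi,L)$ holds if, for each $L'\in[\ell_n,L]$, the box $[0,L']$ is round at $\xi$ with probability at least $\frac12$.
\end{definition}

By \eqref{eq:init} and Lemma~\ref{lem:free}, $R(\xi,\ell_n)$ holds for all $\xi\in A_n$ once $n$ is large.

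\begin{proposition}\label{prop:persist}
Let $\xi_n\in A_n$ and $L_n\ge\ell_n$, and assume $R(\xi_n,L_n)$. Put $r_n=1/(\kappa_nL_n)$. Every subsequence has a further subsequence along which
\[
F_n(x):=L_n\bigl(N(\xi_n+r_nx)-N(\xi_n)\bigr)\to cx
\]
locally uniformly, for some $c\in[1,\infty)$. If $c\le3$, then $R(\xi_n,2L_n)$ holds for large $n$ in that subsequence.
\end{proposition}

\begin{proof}
If $L_n/\ell_n$ is bounded, then $F_n(x)\to x$ by \eqref{eq:init}, and the last claim follows as in Step~3 below. So assume that $L_n/\ell_n\to\infty$. By Helly's theorem we may assume that $F_n$ converges pointwise to a nondecreasing function $F:\R\to[-\infty,\infty]$ with $F(0)=0$.

\emph{Step 1: symmetries of $F$.} Fix $\tau\in(0,1]$. We call the boxes $[k\ell_n,(k+1)\ell_n]\subset[0,\tau L_n]$ \emph{cells}. A cell is \emph{typical} if:
\begin{itemize}
\item its determinant $D$ is at least $\kappa_n\ell_n$;
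\item in a frame adapted to the cell, the distribution of $\arg e_x$ over its points $x$ is within $\e_n$ of uniform, in the L\'evy--Prokhorov metric;
\item $[0,x]$ is good for all but a proportion $\e_n$ of its points $x$.
\end{itemize}
By Lemma~\ref{lem:cell}, stationarity and \eqref{eq:H}, we can choose $\e_n\to0$ so that the expected proportion of cells that are not typical tends to zero. By $R(\xi_n,L_n)$, there are thus $\omega_n$ for which $[0,\tau L_n]$ is round and all but a proportion $o(1)$ of the cells are typical.

Use a frame adapted to $[0,\tau L_n]$. Then $r_n\tr Q_{0,\tau L_n}\le20$. By \eqref{eq:count}, the boxes $[0,tL_n]$ with $\tau/2\le t\le\tau$ have boundedly many eigenvalues in any fixed interval of $x=(E-\xi_n)/r_n$. Some of these boxes are good, so $F$ is finite. Apply (A1) at scale $r_n$, and let $q$ and $\theta_t$ be the resulting limits.

Let $t\in(\tau/2,\tau)$ be a point where $q$ is differentiable. For small $h>0$ and large $n$, the interval $[tL_n,(t+h)L_n]$ contains $(1+o(1))hL_n/\ell_n$ typical cells. The sum of their traces $\tr Q$ is at most $(q'(t)+1)h\kappa_nL_n$. Letting $h\to0$ slowly, we find typical cells located at $(t+o(1))L_n$ with
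\[
\tr Q\le2(q'(t)+1)\kappa_n\ell_n,\qquad D\ge\kappa_n\ell_n .
\]
The matrices which change our frame into frames adapted to these cells are therefore bounded. Consider the points $x$ of such a cell for which $[0,x]$ is good. It follows that the directions $\arg e_x$ become dense modulo $\pi$ in our frame as well. Thus, for every angle $\vartheta$, there are good boxes $[0,t_nL_n]$ with $t_n\to t$ and $\arg e_{t_nL_n}\to\vartheta$ modulo $\pi$.

Put $a=1/t$. Roundness gives $\tau\le r_nD_{0,\tau L_n}\le10\tau$, and \eqref{eq:C2} holds at scale $1/D_{0,\tau L_n}$ with $t/\tau\ge\frac12$ in place of $t$. Hence the maps $\theta_t^{-1}(\theta_t\pm\pi)$ are defined for $|x|\le a/20$, and $T_a=\theta_t^{-1}(\theta_t+\pi)$ satisfies
\begin{equation}\label{eq:T}
\tfrac13\le T_a'(x)\le3,\qquad|T_a''(x)|\le C/a\qquad\text{for }|x|\le a/20,
\end{equation}
with an absolute constant $C$. Given such an $x$, take $\vartheta=\theta_t(x)$. By \eqref{eq:eig}, the corresponding good boxes have consecutive eigenvalues whose rescaled positions tend to $x$ and $T_a(x)$. If $F$ is continuous at both points, then
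\begin{equation}\label{eq:FT}
F(T_a(x))=F(x)+a .
\end{equation}
The preceding eigenvalue shows in the same way that $F$ takes the value $F(x)-a$, for all but countably many such $x$.

The subsequence used here depends on $\tau$, but $F$ does not. Taking $\tau=1,\frac12,\frac14,\dots$, we conclude that $F$ is unbounded above and below. Moreover, for almost every $a>1$ there is a map $T_a$ satisfying \eqref{eq:T} for which \eqref{eq:FT} holds at all but countably many $x$ with $|x|\le a/20$.

\emph{Step 2: $F$ is linear.} The function $X(u)=\inf\{x:F(x)>u\}$ is finite and nondecreasing on $\R$, and it tends to $\infty$ as $u\to\infty$. By \eqref{eq:FT}, it satisfies \eqref{eq:conj} on any bounded interval, for almost every large $a$. Lemma~\ref{lem:reg} shows that $X$ is differentiable everywhere. Being monotone, it is therefore locally absolutely continuous. For fixed $u$ and almost every large $a$,
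\[
X'(u+a)=T_a'(X(u))X'(u).
\]
With $u=0$ this gives $\frac13X'(0)\le X'(a)\le3X'(0)$. In particular $X'(0)>0$. Using the second bound in \eqref{eq:T}, we also get
\[
X'(0)X'(u+a)=X'(u)X'(a)\bigl(1+O(1/a)\bigr).
\]
Integrate over $a\in[K,2K]$. The integrals of $X'(u+a)$ and $X'(a)$ are of order $K$ and differ by $O(1)$. Letting $K\to\infty$, we find $X'(u)=X'(0)$. Hence $F(x)=cx$ with $0<c<\infty$. The convergence $F_n\to F$ is locally uniform by monotonicity.

\emph{Step 3: the slope.} Lemma~\ref{lem:free}, applied at scale $r_n/c$, gives
\[
\frac{Q_{0,tL_n}}{\kappa_nL_n}\to\pi ct\,\Id
\]
in probability, locally uniformly in $t$, in a frame adapted to $[0,L_n]$. On the other hand, sum \eqref{eq:super} over the cells of $[0,L_n]$ and use Lemma~\ref{lem:cell}. This shows that $D_{0,L_n}\ge(\pi-o(1))\kappa_nL_n$ with probability tending to one. So $c\ge1$.

If $c\le3$, then $1<\pi c<10$. With probability tending to one, all boxes $[0,L']$ with $L_n\le L'\le2L_n$ are then round. This proves $R(\xi_n,2L_n)$.
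\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We will use twice the implication
\begin{equation}\label{eq:exp}
\gamma(\xi)>0\quad\Longrightarrow\quad D_{0,L}/L\to\infty\ \text{almost surely}.
\end{equation}
To see it, fix a frame. Since the coefficients are bounded, exponential growth of the transfer matrices implies exponential growth of the larger eigenvalue of $Q_{0,L}$. The smaller eigenvalue is bounded below, because $Q_{0,L}\ge Q_{0,2}>0$ for $L\ge2$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose that the statement fails for each $\delta=\delta_n=1/n$. Then there are ergodic families, numbers $L_n^0$ and compact sets $S_n\subset\R\setminus\Sigma$ with $\rho(S_n)>0$ for which \eqref{eq:H} holds. Here we use inner regularity; the set of energies satisfying \eqref{eq:H} is coanalytic, hence $\rho$-measurable. Let $I_n$, $\kappa_n$, $\ell_n$ and $A_n$ be as in Section~\ref{sec:persist}.

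Define the \emph{density} of an interval $J$ to be $\rho(J)/(\kappa_n|J|)$. Divide $I_n$ into $k_n$ half-open intervals of length $1/(\kappa_n\ell_n)$, and bisect these repeatedly. We call all the resulting intervals \emph{dyadic}. Let $\e=\frac1{10}$. For a sufficiently large $n$, which we now fix and drop from the notation, the following hold.
\begin{enumerate}[(a)]
\item The initial dyadic intervals have density in $[1-\e,1+\e]$, and $\rho(I\setminus A)\le\e\kappa|I|$. Also, $R(\xi,\ell)$ holds for all $\xi\in A$.
\item Let $J$ be a dyadic interval of length $1/(\kappa L)$, and let $\xi\in J\cap A$ satisfy $R(\xi,L)$. Then both halves of $J$ have density at least $1-\e$. If $J$ has density at most $2$, then $R(\xi,2L)$ holds.
\end{enumerate}
Statement (a) follows from \eqref{eq:init}, Lemma~\ref{lem:equi} and Lemma~\ref{lem:free}. A sequence of counterexamples to (b) would contradict Proposition~\ref{prop:persist}, since the densities of $J$ and of its halves would all tend to $c$.

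Call a dyadic interval \emph{active} if it meets $A$ and if every dyadic interval containing it, itself included, has density at most $2$. By (a), (b) and induction, if $J$ is active, then $R(\xi,1/(\kappa|J|))$ holds for all $\xi\in J\cap A$, and both halves of $J$ have density at least $1-\e$. So every active interval and every maximal inactive interval has density at least $1-\e$.

Let $G$ be the set of points of $I$ that lie only in active intervals. Then $I$ is the disjoint union of $G$ and the maximal inactive intervals. Covering $G$ by active intervals gives
\[
\rho(G)\ge(1-\e)\kappa|G|,\qquad\rho|_G\le2\kappa\,dE .
\]
The signed measure $\sigma=\rho-(1-\e)\kappa\,dE$ thus gives nonnegative mass to every piece of this partition, while $\sigma(I)\le2\e\kappa|I|$.

A maximal inactive interval $J$ that meets $A$ has density greater than $2$, so $\rho(J)\le2\sigma(J)$. These intervals therefore have total $\rho$-measure at most $4\e\kappa|I|$. Hence
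\[
\rho(G\cap A)\ge\rho(A)-4\e\kappa|I|\ge(1-6\e)\kappa|I|>0 .
\]
Since $\rho|_G$ is absolutely continuous, $0<N'(\xi)<\infty$ for $\rho$-almost every $\xi\in G$. If $\xi\in G\cap A$, then $R(\xi,L)$ holds for all $L\ge\ell$. So $\PP(D_{0,L}\le10\kappa L)\ge\frac12$ for all such $L$, and \eqref{eq:exp} gives $\gamma(\xi)=0$. Thus $\rho(A\cap\Sigma)>0$. This contradicts $A\subset S\subset\R\setminus\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The implication (iii)$\Rightarrow$(i) follows from Theorem~\ref{thm1}, and (ii)$\Rightarrow$(iii) is clear.

For (i)$\Rightarrow$(ii), let $\xi$ and $\omega$ be as in Lemma~\ref{lem:ac}. By (A1), the Pr\"ufer angle of $[0,L]$ at scale $1/L$ tends to $\arg e_0+\pi N'(\xi)z$. By \eqref{eq:eig}, we then have $\xi_j^L-\xi=O(1/L)$ and $LN'(\xi)(\xi^L_{j+1}-\xi^L_j)\to1$. Since $N$ is differentiable at $\xi$, this gives (ii). The last statement of the theorem follows from \eqref{eq:pure}.
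\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $\xi$, $\omega$ and the frame be as in Lemma~\ref{lem:ac}, and let $|v|$ be the Euclidean length of $v$ in that frame. Then $L\lambda_L(\xi)\to1/(\pi N'(\xi)|v|^2)$. In a frame with first vector $v$, the Weyl function is that of the half-line spectral measure, up to a real constant. The imaginary part of its boundary value is $|v|^{-2}$. So $|v|^{-2}=\pi f_\omega(\xi)$, which proves the first claim.

For the second claim, recall that $\rho$ has no atoms. By Fubini's theorem, $\rho$-almost every $\xi$ has the following property: almost surely, $e_s$ and $e_t$ are linearly independent for almost all pairs $(s,t)$ with $t>s+1$. Take such a $\xi$, and suppose that $\liminf L\lambda_L(\xi)>0$ with positive probability.

By the ergodic theorem, almost surely the set of $s>0$ with $\int_0^Le_s^2=O(L)$ has positive density. So two independent solutions satisfy this bound, and $\tr Q_{0,L}\le C_\omega L$ for large $L$, in a fixed frame. By \eqref{eq:exp}, $\gamma(\xi)=0$. By \eqref{eq:eig} and \eqref{eq:count},
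\[
\rho([\xi-r,\xi+r])\le2C_\omega r/\pi\qquad\text{for all }r>0 .
\]
The singular part of $\rho$ gives no mass to the set of points of finite upper density. Hence $\rho$-almost every such $\xi$ lies in $\Sigma$.
\end{proof}

\appendix

\section{Canonical systems}\label{app:C}

Use $r\tr Q_{s,x}$ as the independent variable in \eqref{eq:can}, filling in jumps linearly in the discrete case. Then $r\,dQ$ becomes $\mathsf H\,d\tau$, where $\mathsf H(\tau)\ge0$ and $\tr\mathsf H=1$. Each site of a Jacobi matrix becomes an interval on which $\mathsf H$ is a constant rank-one projection, that is, an indivisible interval.

The set of such Hamiltonians on $[0,\infty)$ is compact in the weak-$*$ topology. Their transfer matrices depend continuously on $\mathsf H$, locally uniformly in $(\tau,z)\in[0,\infty)\times\mathbb C$. By de Branges' theorem, the map from $\mathsf H$ to its Weyl function is a homeomorphism onto the set of generalized Herglotz functions, with the topology of locally uniform convergence. These results can be found in \cite[Chapter~5]{Re}. We use them in the following two forms.

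\medskip\noindent
(A1) \emph{Suppose that the functions $q_n(t)=r_n\tr Q_{0,tL_n}$ are uniformly bounded on $[0,t_0]$. Along a subsequence, they converge pointwise to a nondecreasing function $q$, and the following holds. If $q$ is continuous at $t$ and $t_n\to t$, then the Pr\"ufer angles of $[0,t_nL_n]$ at scale $r_n$ converge, locally uniformly with all derivatives, to a function $\theta_t$ that does not depend on $(t_n)$. Either $\theta_t$ is constant or $\theta_t'>0$ everywhere. If $r_nQ_{0,tL_n}\to ct\,\Id$ for all $t$, then $\theta_t(z)=\theta_t(0)+ctz$.}

\medskip
To see this, choose the subsequence so that the functions $q_n$, the Hamiltonians and the initial angles converge. Let $y$ solve the limiting system, and put $\theta_t=\arg y(q(t),\cdot)$. Then
\[
\theta_t'(z)=|y(q(t),z)|^{-2}\int_0^{q(t)}y^{\mathsf T}\mathsf Hy\,d\tau .
\]
If this vanishes for one $z$, then $\mathsf H$ annihilates the initial vector almost everywhere on $[0,q(t)]$, and $\theta_t$ is constant. The same statement holds for any other left endpoint.

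\medskip\noindent
(A2) \emph{Suppose that the Weyl functions at $0$ of a sequence of boxes or half-lines, at scales $r_n$, tend to the constant $i$. Then for each $\tau\ge0$ there are points $x_n$ in them with $r_n\tr Q_{0,x_n}\to\tau$. For any such points, $r_nQ_{0,x_n}\to\frac\tau2\Id$, and the Pr\"ufer angles of $[0,x_n]$ satisfy $\theta(z)-\theta(0)\to\tau z/2$.}

\medskip
Indeed, the Weyl function of a box is that of the half-line system obtained by appending an infinite indivisible interval. The constant $i$ is the Weyl function of $\mathsf H=\frac12\Id$, so the Hamiltonians converge to $\frac12\Id$. This limit has no indivisible intervals. Hence the appended intervals escape to infinity, and the jumps of the trace in any bounded range tend to zero.

\section{Kotani theory}\label{app:K}

We use the following results of Kotani \cite{Ko1,Ko2}; for the discrete case see \cite{Si,Da,ALS}. Let $G_\omega$ be the Green function of $H_\omega$. For Lebesgue almost every $\xi$ with $\gamma(\xi)>0$, almost surely $\Im G_\omega(0,0;\xi+i0)=0$. For Lebesgue almost every $\xi$ with $\gamma(\xi)=0$,
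\begin{equation}\label{eq:kot}
\EE\,\Im G_\omega(0,0;\xi+i0)=\pi N'(\xi),
\end{equation}
and almost surely the half-line Weyl functions have nonreal nontangential limits at $\xi$ which satisfy the reflectionless condition $m_+=-\overline{m_-}$.

The measure $\rho$ is the average of the spectral measures associated with $G_\omega(0,0;\cdot)$. So \eqref{eq:kot} identifies $\rho|_\Sigma$ with the average of their absolutely continuous parts. Together with stationarity, this gives \eqref{eq:pure}.

The next lemma is essentially contained in \cite{ALS,ELS}. We include a proof by the method of \cite{ELS} that covers both of our settings.

\begin{lemma}\label{lem:ac}
For $\rho$-almost every $\xi\in\Sigma$, almost surely, there is a frame in which the Weyl function of $[0,\infty)$ has boundary value $i$ at $\xi$ and $Q_{0,L}/L\to\pi N'(\xi)\,\Id$.
\end{lemma}

\begin{proof}
The measure $\rho|_\Sigma$ is absolutely continuous, so the results above apply. Let $\psi$ be the boundary value at $\xi$ of the Weyl solution at $+\infty$. Normalize it so that $\Re\psi$ and $\Im\psi$, in a suitable order, form a frame. In this frame the Weyl function has nontangential limit $i$. Applying (A2) with $r\to0$ gives $Q_{0,L}/\tr Q_{0,L}\to\frac12\Id$.

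The reflectionless condition implies $|\psi(x)|^2=2\Im G_\omega(x,x;\xi+i0)$. By the ergodic theorem and \eqref{eq:kot}, it follows that $\tr Q_{0,L}/L\to2\pi N'(\xi)$.
\end{proof}

\end{document}
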